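\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Harmonic maps and minimal embeddings into symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed connected manifold of dimension at least three is diffeomorphic to an embedded minimal submanifold of a product of round spheres.
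\end{abstract}

\maketitle

\section*{Introduction}

One of the purposes of twistor theory is to produce minimal submanifolds of symmetric spaces. In dimension two it does as much as one could ask: every compact Riemann surface has a conformal minimal immersion into $S^4$ \cite{Bry82} (cf.\ \cite{Law}, where every closed orientable surface is minimally embedded into $S^3$). Deschamps, Loubeau and Pantilie \cite{DLP}, extending \cite{Bry85} and \cite{BurRaw}, endow each Riemannian symmetric space with a twistorial structure and obtain minimal submanifolds of higher dimension. These are K\"ahler, or fibred over complex manifolds. Harmonic morphisms \cite{GegGud}, reduction by symmetry \cite{HsiLaw}, \cite{FirTsi} and minimal products \cite{Zha} also give manifolds of special types. This leaves the basic question of which closed manifolds occur at all. Yau \cite{Yau} asked whether all of them occur in round spheres.

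We answer the question for compact symmetric spaces: \emph{every closed connected manifold of dimension $n\geq3$ has a minimal embedding into a product of round spheres $S^N\times S^n\times\cdots\times S^n$} (Theorem \ref{thm:main}). It is the given smooth manifold which is embedded, without passing to a covering, a product or a connected sum. The number of factors and their radii depend on the manifold. The case of a single sphere is not settled here.

The proof has two parts. Firstly, we construct an immersion into $S^N$ which is harmonic for a metric $C^0$-close to the induced one (Section \ref{s:relaxed}). Its components are sums of localized standing waves. The use of rapid oscillations in charts goes back to Nash \cite{Nas}, the localization by a small resonant potential to von Neumann and Wigner \cite{NeuWig}, and the transversality condition is of the kind studied in \cite{CdV}.

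The difference between the two metrics is a small divergence free stress, and the second part supplies this stress geometrically. We attach many totally geodesic $n$-spheres by Lawlor necks (Section \ref{s:necks}), which does not change the manifold. These necks were glued in Euclidean space by Arezzo and Pacard \cite{ArePac}, and we treat the obstructions by balancing, as in the work of Kapouleas \cite{Kap}. In a homogeneous space, a sphere attached by one neck exerts no net force. It does act as a dipole in each factor onto which it projects, and two spheres which share a factor interact with a strength governed by the radius of that factor. Thus, the necks are the joints of a framework whose tensions we can prescribe through the radii. In Section \ref{s:main} we choose the tensions so that the framework is in equilibrium and carries the required stress.

Throughout, $M$ is a closed connected smooth manifold of dimension $n\geq3$. Schauder and $L^p$ estimates are used without comment.

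\section{Relaxed minimal immersions}\label{s:relaxed}

For an immersion $u:M\to S^N\subseteq\R^{N+1}$, let $g_u$ be the induced metric and $A_u$ the second fundamental form. For a symmetric contravariant two-tensor $T$ put
\begin{equation}\label{e:Phi}
\Phi_u(T)=\Div(T\,\dif u)+(\trace T)\,u=T\cdot A_u+\dif u(\Div T),
\end{equation}
where the operators refer to $g_u$. We write $\dif w\odot\dif u$ for the symmetric part of $\la\dif w,\dif u\ra$.

\begin{defn}
A pair $(u,\tau)$ is a \emph{relaxed minimal immersion} if $T=g_u^{-1}+\tau$ is positive definite and $\Phi_u(T)=0$. It is \emph{rigid} if every $w:M\to\R^{N+1}$ with
$$\la w,u\ra=0,\qquad \dif w\odot\dif u=0,\qquad \Div(T\,\dif w)+(\trace T)\,w=0$$
is of the form $Bu$, with $B\in\so(N+1)$.
\end{defn}

By \eqref{e:Phi}, $\tau$ is then divergence free.

\begin{thm}\label{thm:relaxed}
For any metric $g$ on $M$ and any $\eta>0$ there is a rigid relaxed minimal immersion $(u,\tau)$ such that $|\tau|\leq\eta$ and $g_u$ is within a factor $1\pm\eta$ of a constant multiple of $g$.
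\end{thm}

The proof needs four lemmas.

\begin{lem}\label{lem:dir}
Let $\eta>0$ and $b\in\mathbb N$. For all large $m$ there are an integer $D\leq e^{C\sqrt m}$ and a set $\Gamma\subseteq S^{n-1}\cap D^{-1}\mathbb Z^n$, of diameter at most $\eta$, which cannot be covered by $m^b$ affine hyperplanes. Here $C=C(n,b)$.
\end{lem}
\begin{proof}
The curve $(\cos t,\ \sin t\cos t,\ \dots,\ \sin^{n-2}t\cos t,\ \sin^{n-1}t)$ lies in $S^{n-1}$, and meets each affine hyperplane for at most $2n$ values of $t$ modulo $2\pi$. Choose multiplicatively independent $e^{{\rm i}t_1},\dots,e^{{\rm i}t_{2b+1}}\in\mathbb Q({\rm i})$. The values $t=\sum k_it_i$, with integers $0\leq k_i<\sqrt m$, number at least $m^{b+1/2}$, and give points with a common denominator at most $e^{C\sqrt m}$. A proportion of them, bounded below in terms of $n$ and $\eta$, lies in one set of diameter $\eta$.
\end{proof}

For large $\ell$ put $g_\ell=\ell^4g$ and $h=\ell^{-1/2}$. In the rest of this section, norms and operators refer to $g_\ell$, and constants are independent of $\ell$. Let $U_\alpha$ be the balls of radius $2\ell$ about the points of a maximal $\ell$-separated set, with normal coordinates $x_\alpha$. Each ball meets at most $C(n)$ others. Up to $O(\ell^{-2})$, the metric is Euclidean in these coordinates, and the differentials of the transition maps are constant.

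Let $t_\alpha=4-|x_\alpha|^2/\ell^2$. Extend the functions $e^{-1/t_\alpha}$ by zero, and divide them by a common function to obtain $\chi_\alpha$ with $\sum\chi_\alpha^2=1$. A \emph{wave} is a pair $\iota=(\alpha,j)$ with $1\leq j\leq m$. It will have a phase $\theta_\iota=\la\xi_\iota,x_\alpha\ra+\vartheta_\iota$ on $U_\alpha$, with $\xi_\iota\in S^{n-1}$ and $\vartheta_\iota\in\R$. Define $\ph^0:M\to\R^m$ by
$$\ph^0_j=\sqrt{2/m}\,\sum_\alpha\chi_\alpha\cos\theta_{\alpha j}.$$

\begin{lem}\label{lem:phases}
Given $\eta>0$ and $R'\geq4$, there are $m$ and $c>0$ such that, for large $\ell$, the phases can be chosen so that the following hold at each point, for the waves defined there.

{\rm(a)} Let $k=(k_\iota)$ be integers and $|k|=\sum|k_\iota|\leq R'$. Then $|k\cdot\dif\theta|\geq c$ if $|k|\geq1$, and $\bigl||k\cdot\dif\theta|^2-1\bigr|\geq c$ if $|k|\geq2$.

{\rm(b)} The exterior product of the $\dif\theta_\iota$ of at most $n$ distinct waves has norm at least $c$. For $n+1$ distinct waves and any signs, the simplex with vertices $\pm\dif\theta_\iota$ has volume at least $c$.

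{\rm(c)} $|\ph^0|^2-1$, $\la\ph^0,\dif\ph^0\ra$ and $n\,\dif\ph^0\odot\dif\ph^0-g_\ell$ have norms at most $C(n)\eta$.
\end{lem}
\begin{proof}
Take $b=R'+n+1$, a large multiple $m$ of $2^nn!$, and $\Gamma$ as in Lemma \ref{lem:dir}. Let $\Gamma_j$ run cyclically through the images of $\Gamma$ under the signed permutations of the coordinates. We choose the $\xi_{\alpha j}\in\Gamma_j$ one at a time. Whatever the choices, $\frac nm\sum_j\xi_{\alpha j}\otimes\xi_{\alpha j}={\rm Id}+O(\eta)$.

Up to $O(\ell^{-2})$, it suffices to verify each inequality of (a) and (b) at one common point of the balls involved. Given the inequalities for the earlier waves, each new one holds if the new vector $\xi$ keeps away from a certain affine hyperplane. For the second inequality of (a), this follows from
$$|k_\iota\xi+\zeta|^2-1=2k_\iota\la\xi,\zeta\ra+k_\iota^2+|\zeta|^2-1,$$
where either $|\zeta|$ is bounded below, or no earlier wave occurs and the expression is at least $3$. There are at most $m^b$ such hyperplanes. By compactness there is $c_0>0$ such that, for any $m^b$ hyperplanes, some point of $\Gamma_j$ is at distance at least $c_0$ from all of them. This gives (a) and (b).

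Expand the three expressions in (c). Up to $O(\eta)+O(\ell^{-1})$, they are combinations, with bounded coefficients, of $C(n)$ values of sums
$$\frac1m\sum_j a_j\exp{\rm i}\bigl(\la\xi_{\alpha j},x\ra+\vartheta_{\alpha j}\pm(\la\xi_{\beta j},y\ra+\vartheta_{\beta j})\bigr),\qquad x,y\in\R^n.$$
Here $U_\beta$ meets $U_\alpha$, the sign is $+$ if $\alpha=\beta$, and $a_j$ is a monomial of degree at most two in $\xi_{\alpha j},\xi_{\beta j}$. Proceed ball by ball, taking the $\vartheta_{\alpha j}$ independent and uniformly distributed. The sums are $2\pi D$-periodic and uniformly Lipschitz. Apply Hoeffding's inequality on a net: the probability that a sum involving $\alpha$ and an earlier or equal $\beta$ exceeds $\eta$ somewhere is at most $C(D/\eta)^{2n}e^{-\eta^2m/C}$. This is less than $1$ for large $m$.
\end{proof}

\begin{lem}\label{lem:formal}
For every $R$ there is $R'$ such that, with the above phases, there are $\ph:M\to\R^m$ and $V:M\to\R$ satisfying, in every $C^r$ norm,
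$$\ph-\ph^0=O(h),\qquad V-1=O(h),\qquad(\Delta+V)\ph=O(h^R).$$
\end{lem}
\begin{proof}
Call a tensor \emph{slow} if its $r$-th derivatives are $O(h^r)$, for all $r\geq0$. Let $\tilde\chi_\alpha$ be a slow cutoff, equal to $1$ where $t_\alpha\geq2\ell^{-1/4}$ and supported where $t_\alpha\geq\ell^{-1/4}$. Then $(1-\tilde\chi_\alpha)\chi_\alpha=O(h^\infty)$, and $h^{-1}\tilde\chi_\alpha\,\dif\log\chi_\alpha$ is slow. We work modulo $O(h^\infty)$.

For $\iota=(\alpha,j)$, let $\mathcal E_\iota$ consist of the real sums $\chi_\alpha\sum_ka_ke^{{\rm i}k\cdot\theta}$ in which $|k|$ is bounded, $k$ is congruent modulo $2$ to the basis vector $e_\iota$, and $a_k$ is slow and supported in the balls of all the waves occurring in $k$. On each term, $\Delta$ acts as multiplication by $-|k\cdot\dif\theta|^2$, up to $h$ times a term of the same form.

Start from $\psi_\iota=\chi_\alpha\cos\theta_\iota$ and $V=1$, so that $(\Delta+V)\psi_\iota\in h\mathcal E_\iota$. Suppose that $(\Delta+V)\psi_\iota\in h^r\mathcal E_\iota$ for all $\iota$. If the terms with $k=\pm e_\iota$ are $2h^r\chi_\alpha{\rm Re}(a_\iota e^{{\rm i}\theta_\iota})$, add
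$$-4h^r\sum_\iota{\rm Re}\bigl(a_\iota e^{2{\rm i}\theta_\iota}\bigr)$$
to $V$. This cancels those terms, and at order $h^r$ it creates only terms with $|k|=3$. All the remaining terms of order $h^r$ have $|k|\geq2$. By Lemma \ref{lem:phases}(a) we may divide each of them by $1-|k\cdot\dif\theta|^2$ and subtract it from the corresponding $\psi_\iota$. The errors now lie in $h^{r+1}\mathcal E_\iota$.

During $R$ steps, $|k|$ stays below some $R'$ which depends only on $R$. Put $\ph_j=\sqrt{2/m}\sum_\alpha\psi_{\alpha j}$.
\end{proof}

\begin{lem}\label{lem:rigid}
Suppose that $a-g_\ell^{-1}$, $V-1$ and $\ph-\ph^0$ tend to zero in $C^2$ as $\ell\to\infty$, where $a$ is a symmetric tensor. Put
$$Hw=\Div(a\,\dif w)+Vw,\qquad Pw=\bigl(Hw,\ -\dif w\odot\dif\ph,\ \la w,\ph\ra\bigr),$$
and let $\Pi$ be the $L^2$ projection onto $\so(m)\ph$. Then, for large $\ell$,
$$\|w-\Pi w\|_2\leq C\ell^{n+2}\bigl(\|Pw\|_2+\|H\ph\|_\infty\|w\|_2\bigr).$$
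\end{lem}
\begin{proof}
About any sequence of points, $\ph$ subconverges to a map on $\R^n$ with components $\ph_j=\sum_{\xi\in F_j}a_\xi e^{{\rm i}\la\xi,x\ra}$. The sets $F_j=-F_j\subseteq S^{n-1}$ are finite, disjoint and nonempty, $a_\xi\neq0$, and $F=\bigcup F_j$ inherits (a) and (b). We claim that, for such a limit, every real tempered solution of
$$(\Delta+1)w=0,\qquad\la w,\ph\ra=0,\qquad\dif w\odot\dif\ph=0$$
lies in $\so(m)\ph$.

The Fourier transforms $\hat w_j$ are supported on $S^{n-1}$ and satisfy
\begin{equation}\label{e:Fourier}
\sum_j\sum_{\xi\in F_j}a_\xi\,\hat w_j(q-\xi)\,\bigl(1,(q-\xi)\odot\xi\bigr)=0.
\end{equation}
Near $q\neq0$, only the $\xi$ with $|q-\xi|=1$ contribute. They lie on an affine hyperplane which misses $0$, so they are linearly independent by (b). A linear relation among their vectors $(1,(q-\xi)\odot\xi)$ reads $\sum c_\xi=0$ and $\sum c_\xi\,\xi\otimes\xi=q\odot\sum c_\xi\xi$. The last tensor has rank at most two. Hence a nontrivial relation involves exactly two elements $\xi',\xi''$, and then $q=\xi'+\xi''$.

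Let $\zeta\in S^{n-1}\setminus F$, $\xi\in F_j$ and $q=\zeta+\xi$. A relation at $q$ would give three independent elements of $F$ with $|\xi'+\xi''-\xi|=1$, contrary to (a). So \eqref{e:Fourier} forces $\hat w_j=0$ near $\zeta$. Thus $w_j=\sum_{\xi\in F}a_\xi\beta_{j\xi}e^{{\rm i}\la\xi,x\ra}$, with polynomials $\beta_{j\xi}$.

By (a), a nonzero sum $\xi+\xi'$ determines the pair $\{\xi,\xi'\}$. For $\xi\in F_j$ and $\xi'\in F_l$ with $\xi+\xi'\neq0$, the equation $\la w,\ph\ra=0$ therefore gives $\beta_{j\xi'}+\beta_{l\xi}=0$. It follows that $w=B(x)\ph$, with $B$ skew. The last equation gives $\dif B_{jl}\odot(\xi-\xi')=0$, so $B$ is constant. This proves the claim.

On $M$, let $e(x)$ be the distance from $w$ to $\so(m)\ph$ in $L^2$ of the unit ball about $x$, attained at $B(x)\ph$. The components of every limit are linearly independent, so
$$|B(x)-B(y)|\leq C\bigl(1+{\rm dist}(x,y)\bigr)\max e.$$
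We have $\max e\leq C(\|Pw\|_2+\|H\ph\|_\infty\|w\|_2)$. Otherwise, normalize $\max e=e(x)=1$ along a sequence $\ell\to\infty$ for which the bracket tends to zero. Then $w-B(x)\ph$ subconverges in $H^1_{\rm loc}$ to a solution as above, with at most linear growth and with $e(0)=1$. This contradicts the claim. The lemma follows, as $M$ has diameter $O(\ell^2)$ and volume $O(\ell^{2n})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relaxed}]
Take $R=10n+20$, $a=g_\ell^{-1}$, and $\ph,V$ from Lemma \ref{lem:formal}. We have
$$P^*(\dot\ph,\dot a,\dot V)=H\dot\ph+\Div(\dot a\,\dif\ph)+\dot V\ph.$$
Fix $s>n+4$. The operator $P^*P+\Pi$ has principal part $\Delta^2$. By Lemma \ref{lem:rigid}, its inverse $H^s\to H^{s+4}$ has norm $O(\ell^{2n+4})$. Since $\|H\ph\|_{H^s}=O(\ell^nh^R)$, the contraction principle solves
$$(P^*P+\Pi)w=-H\ph-\Div(\dot a\,\dif\dot\ph)-\dot V\dot\ph,\qquad(\dot\ph,\dot a,\dot V)=Pw,$$
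with $\|w\|_{H^{s+4}}\to0$. The equation is elliptic, so $w$ is smooth.

The corrected data $(\ph',a',V')=(\ph,a,V)+Pw$ satisfy $H'\ph'=B\ph$ for some $B\in\so(m)$. As $H'$ is scalar and symmetric, $0=\int\la H'\ph',B\ph'\ra=\int\la B\ph,B\ph'\ra$. Hence $B=0$.

Put $u=\ph'/|\ph'|$, and define $\tau$ by
$$|\ph'|^2a'\vol_{g_\ell}=n^{(n-2)/2}(g_u^{-1}+\tau)\vol_{g_u}.$$
By Lemma \ref{lem:phases}(c), $ng_u-g_\ell$ and $\tau$ are $O(\eta)$. The operator $w\mapsto|\ph'|H'(|\ph'|w)$ is $\Div(|\ph'|^2a'\,\dif w)$ plus a multiple of $w$, and it annihilates the unit vector $u$. Thus $(u,\tau)$ is a relaxed minimal immersion. It is rigid by Lemma \ref{lem:rigid}, applied to the corrected data and to $|\ph'|w$.
\end{proof}

\section{Lawlor necks and totally geodesic spheres}\label{s:necks}

From now on $\alpha=1/2$ is a H\"older exponent. Let $X=S^N\times\prod_aS^n$ be a finite product, with the metric
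$$\kappa^{-2}\Bigl(g_{S^N}+\sum_ac_a^2\,g_{S^n}\Bigr).$$
We use coordinates $x\in\R^n$, $y\in\R^{N-n}$, $z_a\in\R^n$, in which the points of the factors are positive multiples of $(1,\kappa x,\kappa y)$ and $(1,\kappa z_a)$. A Killing field is a \emph{translation} if its covariant derivative vanishes at the origin, and a \emph{rotation} if it vanishes there. Its \emph{flux} through a closed hypersurface of a submanifold is the integral of its conormal component.

For the graph of $Y=(y,z)$ over a domain in $\R^n$, with induced metric $G$, put
$$\mathcal M_y(Y)=\partial_i\Bigl(\frac{\sqrt{\det G}\,G^{ij}\partial_jy}{1+\kappa^2|x|^2+\kappa^2|y|^2}\Bigr),\qquad
\mathcal M_a(Y)=\partial_i\Bigl(\frac{\sqrt{\det G}\,G^{ij}\partial_jz_a}{1+\kappa^2|z_a|^2}\Bigr).$$
Up to constant factors, these are the densities $\la H,K\ra\vol_G$, where $H$ is the mean curvature vector and $K$ is a translation in $y$ or in $z_a$. So a $C^1$-small graph is minimal if and only if $\mathcal M(Y)=0$.

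Fix $C_1$, and assume $C_1^{-1}\leq c_a\leq C_1$. Suppose that at most $C_1$ of the factors, including one labelled $0$, are called \emph{active}, and that
$$\sum_{a\ \rm active}c_a^2=\tan^2(\pi/n).$$
The other factors are \emph{passive}. For each active $a$ let $O_a\in{\rm O}(n)$. Fix a radial cutoff $\chi$, equal to $0$ for $|x|\leq1/2$ and to $1$ for $|x|\geq1$, and put
$$\zeta(x)=\bigl(\chi|x|^{-n}+(1-\chi)2^{-n}\bigr)x.$$

In the following statement, the constants and the quantities $o(1)$, which tend to zero with $\ep$, depend only on $n$ and $C_1$. In particular, they do not depend on $N$ or on the number of factors.

\begin{prop}\label{prop:disc}
Let $\ep$ be small, $\kappa\leq\ep$ and $\delta=\ep^n$. Let $h=(h_y,h_a)$ be boundary values on $\{|x|=2\}$, with $\|h\|_{C^{2,\alpha}}\leq C_1\delta$, and let $\tilde h$ be their Euclidean harmonic extension. There are $\mu=o(1)$ and an embedded $n$-disc $\Sigma\subseteq X$, bounded by the graph of $h$, such that the following hold once $c_0$ is replaced by $(1+\mu)c_0$.

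{\rm(i)} $\Sigma$ contains a minimal graph $Y$, of slope $o(1)$ in $y$, over $\{C\ep\leq|x|\leq2\}$. On this graph,
$$\bigl|z_0-\tilde h_0-\delta(|x|^{-n}-2^{-n})O_0x\bigr|\leq\tfrac12\delta|x|^{1-n}.$$
The rest of $\Sigma$ avoids $\{|z_0|\leq\ep/C\}$. For passive $a$ we have $|z_a|\leq\max|h_a|$ on $\Sigma$.

{\rm(ii)} Put $\hat Y=\chi Y+(1-\chi)\tilde h$ and $f=\mathcal M(\hat Y)$. Then $\|\hat Y\|_{C^{2,\alpha}}\leq C\delta$, $f$ is supported in $\{|x|\leq1\}$, $\int f_a=0$ for all $a$, and
\begin{gather*}
\|f_y\|_{C^\alpha}\leq o(1)\|h_y\|_{C^{2,\alpha}},\qquad
\|f_a\|_{C^\alpha}\leq o(1)\|\dif h_a\|_{C^{1,\alpha}}\quad(a\text{ passive}),\\
\|f_a-\delta O_a\Delta\zeta\|_{C^\alpha}\leq o(1)\delta\quad(a\text{ active}).
\end{gather*}

{\rm(iii)} The Killing fields of the passive factors have zero flux through $\partial\Sigma$. Suppose that the same holds for the rotations of the active factors, and let $\mathcal F\in\R^n$ be the flux of the $x$-translations. Then the flux of a unit $x$-rotation is at most $C\ep|\mathcal F|$, and $\Sigma$ is minimal if $\mathcal F=0$.

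Moreover, $\mu$ and $\hat Y$ depend continuously on $(h,c,O)$, with the $C^2$ topology on $h$ and $\hat Y$.
\end{prop}

By applying isometries of the factors, we may assume $O_a={\rm Id}$. Rescale by $1/\ep$, and put $R=2/\ep$ and $\rho=1/(\kappa\ep)$. As $\rho\to\infty$, $X$ tends to a Euclidean space, and its Killing fields tend to the infinitesimal motions of the factors.

Let $U$ be the subspace on which $y$ and the passive $z_a$ vanish, and the active $z_a$ have a common value $z$. The coordinate $x+{\rm i}\tan(\pi/n)z$ identifies $U$ isometrically with $\mathbb C^n$. It contains the special Lagrangian neck (\cite{HarLaw}, \cite{Lawlor})
$$\mathcal L=\bigl\{\lambda\omega\ \big|\ \omega\in S^{n-1},\ {\rm Im}\,\lambda^n=n\tan(\pi/n),\ 0<\arg\lambda<\pi/n\bigr\}.$$
Its \emph{lower end} is a graph $z=|x|^{-n}x+O(|x|^{1-3n})$. Its \emph{upper end} is congruent to this one and asymptotic to the plane $z=x$. Let $r$ be $1$ plus the distance from the waist, and put $\beta=\frac94-n$, so that $2-n<\beta<1-\frac n2$. We need the following spaces:
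\begin{itemize}
\item $\mathfrak t$, the translations of the active factors;
\item $\mathfrak n$, spanned by the Killing fields of the active factors and the $x$-translations;
\item $\mathfrak m$, spanned by the Killing fields of the active factors, the translations in $y$ and in the passive factors, and the rotations which mix $x$ with $y$;
\item $\mathcal K$, spanned by the normal parts, along $\mathcal L$, of the $x$-translations, the rotations of the active factors, and the position vector.
\end{itemize}
The elements of $\mathcal K$ are Jacobi fields which are $O(r^{1-n})$ on the lower end.

Fix ${\rm O}(n)$-invariant cutoffs $\psi$ and $\chi_0$ on $\mathcal L$. Here $\psi$ is $0$ on the lower end and $1$ on the upper end, and $\chi_0\not\equiv0$ is compactly supported in $\{\psi=0\}$. Let $S_-$ and $S_+$ be invariant spheres in the two ends, beyond the supports of $\chi_0$ and $\dif\psi$. If $k\in\mathfrak n$ and $\chi_0k^\perp=0$, then $k$ is tangent to $\mathcal L$ by analyticity. So it preserves both asymptotic planes, and $k=0$.

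Let $J$ be the Jacobi operator. With $\mathbf n$ the conormal pointing to the upper end, put
$$W_\pm(\Xi,K)=\int_{S_\pm}\la\nabla_{\mathbf n}\Xi,K^\perp\ra-\la\Xi,\nabla_{\mathbf n}K^\perp\ra.$$
This is the derivative of the flux of $K$ under the normal variation $\Xi$.

\begin{lem}\label{lem:neck}
Let $\Xi=\ph+\psi K^\perp+\mu(z_0\partial_{z_0})^\perp$, where $K\in\mathfrak m$ and $\nabla^j\ph=O(r^{\beta-j})$ for $j\leq2$. Suppose that $J\Xi=\chi_0k^\perp$ with $k\in\mathfrak n$, that $W_+(\Xi,\mathfrak m)=0$ and $W_-(\Xi,\mathfrak t)=0$, and that $\chi_0\ph$ is $L^2$-orthogonal to $\mathcal K$. Then $\ph$, $K$, $\mu$ and $k$ vanish.
\end{lem}
\begin{proof}
We may compute $W_\pm$ at infinity. On the lower end $\Xi=O(r^\beta)$, so $W_-$ vanishes on $\mathcal K$, and hence on $\mathfrak n$. A translation along the plane $z=x$ has normal part $O(r^{-n})$ on the upper end, where $\Xi=O(r)$. So $W_+$ vanishes on it, and hence on $\mathfrak n$. Green's formula gives $\int\chi_0|k^\perp|^2=0$, whence $k=0$.

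Now pair $\Xi$ with the normal part of the position vector. On the upper end this is asymptotic to a nonzero multiple of $r^{1-n}{\rm i}e^{{\rm i}\pi/n}\omega$. The term $\ph$ contributes nothing, by decay, and $K$ contributes nothing, by ${\rm O}(n)$-invariance. The last term contributes a nonzero multiple of $\mu$, because $\cos(\pi/n)\neq0$. So $\mu=0$.

The components of $\Xi$ orthogonal to $U$ are harmonic functions. Expand a $y$-component in spherical harmonics. As $W_+(\Xi,\mathfrak m)=0$, its parts of degrees $0$ and $1$ are combinations of $1$ and the $x_j$. They decay on the lower end, so they vanish. Hence $K$ has no part involving $y$.

Subtract from $\Xi$ the normal parts of the rotation in $K$ and of a suitable $x$-translation. The result tends to zero on the lower end, and to a constant vector orthogonal to $U$ on the upper end, both at the rate $r^\beta$. Its components orthogonal to $U$ have zero flux, so they vanish, by integration by parts.

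What remains is a Jacobi field in $U$, of size $O(r^\beta)$. On a special Lagrangian submanifold of $\mathbb C^n$, the complex structure identifies $J$ with the Hodge Laplacian on one-forms \cite{McL}. As $2\beta<2-n$, integration by parts shows that our one-form is closed and coclosed. So it is the differential of a harmonic function of sublinear growth. By separation of variables and the maximum principle, this function is ${\rm O}(n)$-invariant. Such differentials form a line, which corresponds to the position vector. Thus $\Xi\in\mathcal K$, and the orthogonality gives $\Xi=0$. Then $K^\perp$ decays on the upper end, so $K=0$ and $\ph=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:disc}]
\emph{The equations.} Place $\mathcal L$ in the rescaled $X$ by means of the coordinates. Cut off its lower end to $z=0$ over $R/4\leq|x|\leq R/2$, and stop at $|x|=R$. Cut off its upper end to $z=x$ where $r$ is comparable to $\rho^{1/2}$, and continue it by the totally geodesic diagonal $n$-sphere containing that plane. We obtain an ${\rm O}(n)$-invariant disc $\Sigma_0$.

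Let $C^{j,\alpha}_\gamma$ be the scale invariant H\"older space of normal fields of size $O(r^\gamma)$. The mean curvature of $\Sigma_0$ has norm $O(R^{1-n-\beta})=O(\ep^{5/4})$ in $C^{0,\alpha}_{\beta-2}$.

The unknowns are $\ph\in C^{2,\alpha}_\beta$, $K\in\mathfrak m$, $\mu\in\R$, $k\in\mathfrak n$ and $k'\in\mathfrak m$. We measure $K$ and $k$ by their one-jets at the origin, and $k'$ by its supremum on the diagonal sphere. Let $\Sigma$ be the image of $\exp(\psi K)\circ\exp\ph$, and use the metric with $(1+\mu)c_0$. Regard the mean curvature $H$ as a one-form, pulled back to the fibres of the normal bundle of $\Sigma_0$. Let $\chi_1$ be a cutoff at scale $\rho$, supported in the far half of the diagonal sphere. We impose:
\begin{itemize}
\item $H=\chi_0k^\perp+\rho^{\beta-2}\chi_1k'^\perp$, and $\partial\Sigma$ is the graph of $h$;
\item the fluxes of ${\rm Ad}(\exp K)\mathfrak m$ through $S_+$, and of $\mathfrak t$ through $S_-$, vanish;
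\item $\int\chi_0\la\ph,\cdot\ra=0$ on $\mathcal K$, and $\rho^{-n-\beta}\int\chi_1\la\ph,\cdot\ra=0$ on $\mathfrak m$, normed as for $k'$.
\end{itemize}
The normal geodesics at $\partial\Sigma_0$ keep $x$ fixed. So the boundary condition is a Dirichlet condition on $\ph$, with data of norm $O(\ep^{5/4})$. The fluxes vanish for $\Sigma_0$, by symmetry.

\emph{The linearization is uniformly invertible.} It has index zero. It splits into a problem of bounded rank, and copies of one scalar problem for the $y$-directions and of another for the passive directions. So we may assume that the dimension of $X$ is fixed. Suppose that, as $\ep\to0$, there are unknowns of norm $1$ whose images tend to zero.

On compact parts of $\mathcal L$ they subconverge to a solution of the problem in Lemma \ref{lem:neck}, since changing $c_0$ amounts to stretching $z_0$. So $K,\mu,k\to0$, and $\ph\to0$ locally.

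At scale $\rho$, the fields $\rho^{-\beta}\ph$ subconverge to a solution of $J\ph=\chi_1k'^\perp$ on the punctured diagonal sphere. The singularity is removable, because $\beta>2-n$. Up to scale, $J$ is here a sum of copies of $\Delta+n$ and $\Delta$ on functions, and of $-\nabla^*\nabla+n-1$ on vector fields. For $n\geq3$, their kernels are the linear functions, the constants and the Killing fields. So the normal part identifies $\mathfrak m$ with $\ker J$. Pairing with $k'$ gives $k'=0$, and the last orthogonality condition gives $\ph=0$.

At scale $R$ on the lower end, and at the intermediate scales on both ends, the limits are harmonic and $O(|x|^\beta)$. They are defined on a punctured ball, with zero boundary values, or on $\R^n\setminus\{0\}$. So they vanish. Hence $\sup r^{-\beta}|\ph|\to0$, and the Schauder estimates give a contradiction.

\emph{The solution.} At scale $r$ the geometry of $\Sigma_0\subseteq X$ is bounded, independently of the number of factors, and $|\ph|/r\leq\|\ph\|$. Also, $K$ affects $H$ only on the support of $\dif\psi$, and the diagonal sphere is totally geodesic for every $\mu$. So the equations have uniformly bounded second derivatives near zero. The contraction principle gives a locally unique solution, of norm $O(\ep^{5/4})$ and uniformly Lipschitz in the Dirichlet data. Continuity follows from uniqueness and compactness. The displacement is $o(r)$ and its derivative is $o(1)$, so $\Sigma$ is embedded.

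Beyond $S_+$, the flux condition gives $\int\la H,{\rm Ad}(\exp K)k'\ra=0$. This integral is comparable to $\rho^{n+\beta-2}|k'|^2$, so $k'=0$.

The passive components of $H$ vanish. Hence the passive projections are harmonic maps into small balls. They have zero fluxes, and their coordinates satisfy the maximum principle. Together with the condition on $S_-$, this gives $\int f_a=0$ for all $a$.

The flux of a Killing field $K'$ through $\partial\Sigma$ is $\int\chi_0\la k^\perp,K'\ra+o(1)|k||K'|$. Thus $|k|$ is bounded by a multiple of the fluxes of $\mathfrak n$, and it bounds all the fluxes. Scaling back gives (iii).

\emph{The graph.} Return to the original scale. On the lower end, $\Sigma$ differs from $\Sigma_0$ by $O(\delta|x|^\beta)$. If $h_y=0$ then $y=0$, by uniqueness and reflection. So the Lipschitz dependence gives $|y|\leq C\|h_y\|_{C^{2,\alpha}}|x|^\beta$. For passive $a$, the oscillation of $z_a$ is at most that of $h_a$.

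Regard $\mathcal M(Y)=0$ as a linear equation for each component. Its coefficients tend to those of $\Delta$, locally on $\{0<|x|\leq2\}$. Singularities of size $O(|x|^\beta)$ are removable. By compactness, on compact subsets of $\{0<|x|<2\}$ and in $C^{2,\alpha}$, we obtain
\begin{gather*}
y-\tilde h_y=o(1)\|h_y\|,\qquad z_a-\tilde h_a=o(1)\|\dif h_a\|\quad(a\text{ passive}),\\
z_a-\tilde h_a=\delta(|x|^{-n}-2^{-n})x+o(\delta)\quad(a\text{ active}).
\end{gather*}
This gives (ii). It also gives the inequality in (i), except for small $|x|$, where that inequality follows from $\beta>1-n$ and the expansion of the lower end. The lower bound for $|z_0|$ off the graph holds on $\Sigma_0$, and hence on $\Sigma$.
\end{proof}

\section{Minimal embeddings into products of spheres}\label{s:main}

\begin{thm}\label{thm:main}
Every closed connected smooth manifold of dimension $n\geq3$ has a minimal embedding into a Riemannian product $S^N\times S^n(c_1)\times\cdots\times S^n(c_k)$ of round spheres, for suitable $N$, $k$ and radii $c_1,\dots,c_k$.
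\end{thm}

Fix a metric $g$ on $M$ with finite isometry group; a generic metric has this property \cite{Ebi}.

\begin{lem}\label{lem:Killing}
A metric sufficiently $C^0$-close to $g$ has no nonzero Killing field.
\end{lem}
\begin{proof}
Otherwise there are effective circle actions whose bi-Lipschitz constants, for $g$, tend to $1$. By the Arzel\`a--Ascoli theorem, their elements approach the isometry group of $g$ uniformly. By connectedness, they approach the identity. This contradicts Newman's theorem \cite{Dre}, by which the largest orbit of a nontrivial periodic homeomorphism of $M$ has diameter bounded below in terms of $(M,g)$.
\end{proof}

Let $(u_0,\tau_0)$ be given by Theorem \ref{thm:relaxed}, with $\eta$ so small that $g_0=g_{u_0}$ has no Killing fields. Let $\nu$ be the normal bundle of $u_0$ in $S^N$, let $\pi:\R^{N+1}\to\nu$ be the orthogonal projection, and put $\mathfrak k=\pi(\so(N+1)u_0)$. Let $p=8n$.

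For a section $v$ of $\nu$, put $u=(u_0+v)/|u_0+v|$ and $j=\vol_{g_u}/\vol_{g_0}$. The divergence $\Div_0$ of $g_0$, on symmetric tensors, has the right inverse $\mathcal R=\Div_0^*(\Div_0\Div_0^*)^{-1}$. If $g_u$ is $W^{1,p}$-close to $g_0$, then $\mathcal R_u=\mathcal R(\Div_u\mathcal R)^{-1}:L^p\to W^{1,p}$ is a right inverse of $\Div_u$. For a smooth symmetric tensor $t$ with $\Div_0t=0$, define
$$\tau=(1-\mathcal R_u\Div_u)(\tau_0+t),\qquad\Psi(v,t)=\pi\bigl(j\,\Phi_u(g_u^{-1}+\tau)\bigr).$$
Thus $\Div_u\tau=0$ and $\Psi(0,0)=0$. Write $\Psi=L+Q$, where $L$ is the linearization at zero.

\begin{lem}\label{lem:macro}
If $t$ ranges over a suitable finite dimensional space $\mathcal T$, then $L$ has a bounded right inverse $\mathcal G:W^{-1,p}\cap\mathfrak k^\perp\to W^{1,p}\times\mathcal T$. For $v$ in a bounded subset of $W^{2,p}$ and $\|v\|_{1,p}+|t|\leq\lambda$, we have, as $\lambda\to0$,
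$$\|v\|_{C^1}+\|g_u-g_0\|_{1,p}+\|\tau-\tau_0\|_{1,p}=O(\lambda^{7/8}),\qquad\|Q\|_{-1,p}=O(\lambda^{7/4}).$$
\end{lem}
\begin{proof}
The operator $L(\cdot,0)$ is elliptic, with principal part $(g_0^{-1}+\tau_0)\cdot\nabla^2$. So it suffices to show that a smooth section $w_0$ of $\nu$ which is orthogonal to all the $L(v,t)$ lies in $\mathfrak k$.

As $L(0,t)=t\cdot A_{u_0}$, the tensor $\la w_0,A_{u_0}\ra$ is orthogonal to $\ker\Div_0$. Hence it is the symmetric derivative of a vector field $Z$. Then $w=w_0+\dif u_0(Z)$ satisfies $\la w,u_0\ra=0$ and $\dif w\odot\dif u_0=0$.

Let $\mathcal E(u,a)=\Div_0(a\,\dif u)+a(\dif u,\dif u)u$, so that $\Psi=\pi\mathcal E(u,a)$ for $a=j(g_u^{-1}+\tau)$. Put $a_0=g_0^{-1}+\tau_0$ and $H_0=\Div_0(a_0\dif\,\cdot)+\trace a_0$. For any variation of $(u_0,a_0)$, the two identities for $w$ give
$$\int\la w,\dif\mathcal E(\dot u,\dot a)\ra=\int\la H_0w,\dot u\ra.$$
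For the variation given by $v$, $\dif\mathcal E$ is normal by \eqref{e:Phi}. So it equals $L(v,0)$, and the integral vanishes. For a variation by diffeomorphisms, $\dif\mathcal E=0$. Finally, $\la H_0w,u_0\ra=0$ follows by differentiating $\la w,u_0\ra=0$ twice. Hence $H_0w=0$, and rigidity gives $w_0\in\mathfrak k$.

The bound for $\|v\|_{C^1}$ follows by interpolation, as $n/p=1/8$. We have $g_u-g_0=-2\la v,A_{u_0}\ra+O(|v|^2+|\nabla v|^2)$, which gives the bound for $g_u$. The tensor $\tau\in W^{1,p}$ is a smooth function of $(g_u,t)\in W^{1,p}\times\mathcal T$. Its derivative at $(g_0,0)$ has order zero, so it is also bounded on $L^p$. Thus $a-a_0$ is $O(\lambda^{7/8})$ in $C^0$, and differs from its linearization by $O(\lambda^{7/4})$ in $L^p$. The divergence form of $\mathcal E$ now gives the bound for $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We choose, in this order: small numbers $\eta_0$, $\eta_1$ and $\ep$; the pair $(u_0,\tau_0)$, with $\eta=\delta^3$, where $\delta=\ep^n$; a large number $\Lambda$; and small numbers $\lambda$ and $d$. Constants $C$ depend only on $(M,g)$. Constants $C'$ may depend on everything except $\lambda$ and $d$. We write $o(1)$ for a quantity which is as small as we wish once $\ep$, and subsequently $\lambda$ and $d$, are small.

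\medskip
\emph{Step 1: the framework.} Let the \emph{nodes} $q_i$ form a maximal $10d$-separated set in $(M,g_0)$. An \emph{edge} $e=ij$, $i<j$, is a pair of nodes at distance at most $1000nd$. The space $X$ has $\kappa=d$, one factor $S^n$ for each node $i$, and two factors $e+$, $e-$ for each edge. Their radii are given by
$$c_{e\pm}^2=\gamma(1\pm s_e),\qquad c_i=(1+\mu_i)\bigl(\tan^2(\pi/n)-2\gamma\deg i\bigr)^{1/2},$$
where $\gamma=\gamma(n)>0$ is small. The factors active at $q_i$ are the factor $i$, which plays the role of $0$, and those of the edges at $i$.

Fix orthonormal frames at the nodes. Put $O_{ii}={\rm Id}$. For $e=ij$ and $a=e\pm$, put
$$O_{ia}={\rm Id},\qquad O_{ja}=\pm\exp(\Omega_a)P_eT_e,\qquad\Omega_a\in\so(n).$$
Here $T_e$ is the parallel transport from $q_j$ to $q_i$, and $P_e$ is the reflection which reverses the direction of the edge.

Let $z_a^\Omega$ be the sum of the functions $O_{ia}\zeta$ over the one or two nodes at which $a$ is active. Each is written in normal coordinates of $d^{-2}g_0$ at its node, and cut off radially at radius $d^{-1/2}$. We write $z_a^0$ when $\Omega_a=0$.

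Let $B_i^*$ be the ball of radius $20d$ about $q_i$. For a tensor $f$, let $|f|_i$ be its supremum plus $d^\alpha$ times its H\"older seminorm, on $B_i^*$. Let $r_{ia}d$ be the distance from $q_i$ to the first node of $a$. Put
$$[f]^p=\sum_id^n|f|_i^p,\qquad\|z\|_a^p=\sum_i(1+r_{ia})^{(n-1/4)p}\,\|\dif z\|^p_{C^{1,\alpha}(B_i^*,\,d^{-2}g_0)}.$$
Let $\mathcal X$ be the set of $(v,t,z,\Omega,\mu,s)$, with $v$ and $z_a:M\to\R^n$ of class $C^{2,\alpha}$, such that
\begin{gather*}
\|v\|_{1,p}+|t|\leq\lambda,\qquad[\nabla^2v]\leq\Lambda,\qquad\textstyle\int z_a=0,\qquad\|z_a-\delta z_a^0\|_a\leq\eta_0\delta,\\
|\Omega_a|\leq\eta_1,\qquad|\mu_i|\leq\eta_0,\qquad|s_e|\leq1/2.
\end{gather*}
It is convex, and compact in the $C^2$ topology. We take $\Lambda$ so large that $[A_u]\leq C\Lambda$ on $\mathcal X$, for small $\lambda$ and $d$.

A point of $\mathcal X$ gives an immersion $F=(u,z):M\to X$. At each node, use the coordinates $(x_i,y_i)$ of Section \ref{s:necks} centred at $u(q_i)$, with the $x$-axes along the orthonormalized image of the frame. Let $B_i\subseteq M$ be the neighbourhood $\{|x_i|\leq2\}$ of $q_i$. Since $|A_u|_i\leq C'd^{-1/8}$, we have $\|y_i\|_{C^{2,\alpha}}\leq C'd^{7/8}$ on balls $|x_i|\leq C'$. Therefore:
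\begin{equation}\label{e:flat}
\parbox{0.82\textwidth}{on such balls, $d^{-2}g_u$ is Euclidean up to $C'd^{7/4}$ in $C^1$, and the transition maps are rigid motions up to $C'd^{7/4}$ in $C^2$.}
\end{equation}

As $\|z_a\|_a\leq C\delta$ and $\int z_a=0$, integration gives
\begin{equation}\label{e:decay}
\|z_a\|_{C^{2,\alpha}(B_i^*,\,d^{-2}g_0)}\leq C\delta(1+r_{ia})^{5/4-n}.
\end{equation}
The squares of these bounds have sum over $a$ at most $C\delta^2$, because $2n-\frac52>n$. So Proposition \ref{prop:disc} applies to $F|_{\partial B_i}$, with $C_1=C$. In it we use the radius of the factor $i$ without $1+\mu_i$, and the current values of the other radii. It gives a disc $\Sigma_i$, a number $\mu_i'=o(1)$, a graph $\hat Y_i$ and densities $f_{iy}$, $f_{ia}$.

Let $d^{-2}G$ be the metric induced by $F$. Define $S$ and $\Phi$ by
$$G^{-1}\vol_G=(g_u^{-1}+S)\vol_{g_u},\qquad\Phi=\Phi_u(g_u^{-1}+S).$$
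Then $\Phi\vol_{g_u}$ is the tension field of $u:(M,G)\to S^N$, times $\vol_G$. Since the mean curvature of $F$ is normal, $\Div_uS=0$ wherever all the other projections of $F$ are harmonic.

In the next three steps we define new values $z'$, $\Omega'$, $s'$, $v'$, $t'$.

\medskip
\emph{Step 2: the dipoles.} Let $z_a'$ be the solution with mean zero of
$$\Div\bigl((1+d^2|z_a|^2)^{-1}\dif z_a'\bigr)\vol=\sum_if_{ia},$$
for the metric $d^{-2}G$. It exists because $\int f_{ia}=0$.

Calder\'on--Zygmund operators are bounded on $L^p$ with a Muckenhoupt weight, with norm controlled by the $A_p$ constant of the weight \cite{CoiFef}. The weight in $\|\cdot\|_a$ has $A_p$ constant at most $C$, because $(n-\frac14)p<n(p-1)$. We apply this to $\nabla\Delta_g^{-1}\Div_g$, which is unchanged by rescaling $g$. A Neumann series extends the bound to our equation, whose coefficients are $C^0$-close to those of a multiple of $g$.

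A density on $B_i$ with integral zero is the divergence of a field of comparable size, supported in a slightly larger ball \cite{Bog}. Proposition \ref{prop:disc}(ii) and the local Schauder estimates now give
\begin{equation}\label{e:z}
\|z_a'-\delta z_a^\Omega\|_a\leq o(1)\bigl(\delta+\|z_a\|_a\bigr)=o(\delta).
\end{equation}
The cutoff in $z_a^\Omega$ is harmless, because $|\dif\zeta|=O(|x|^{-n})$ and $p/4>n$. As $\|z_a^\Omega-z_a^0\|_a\leq C\eta_1$, the function $z'$ satisfies the bounds defining $\mathcal X$.

For $e=ij$ and $a=e\pm$, put $N_a=\int_{B_j}z_a'\wedge f_{ja}\in\so(n)$. If $\phi$ is harmonic near the unit ball, then
\begin{equation}\label{e:dipole}
\int\phi\,\Delta\zeta=-|S^{n-1}|\,\nabla\phi(0).
\end{equation}
Write $e$ also for the vector $x_i(q_j)$, and let $D_e=\dif\zeta(e)P_e$. In the Euclidean limit, $D_e$ is symmetric, with eigenvalues $|e|^{-n}(n-1,1,\dots,1)$. By \eqref{e:z} and \eqref{e:dipole}, $\delta^{-2}N_a$ is, up to $o(1)$, a fixed nonzero multiple of the skew part of $\pm D_e\exp(-\Omega_a)$. Hence
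$$\delta^{-2}N_a=\mathcal D_a\Omega_a+O(\eta_1^2)+o(1),$$
where $\mathcal D_a$ is a nonzero multiple of the Euclidean limit of $\Omega\mapsto D_e\Omega+\Omega D_e$, and is uniformly invertible. Put $\Omega_a'=\Omega_a-\delta^{-2}\mathcal D_a^{-1}N_a$. Then $|\Omega_a'|\leq\eta_1$.

\medskip
\emph{Step 3: the tensions.} In this step all lengths are rescaled by $1/d$. We use the metric $d^{-2}g_u$, and regard symmetric tensors as endomorphisms. Fix a partition of unity $\psi_k$, with bounded derivatives, subordinate to the $B_k^*$ and equal to $1$ on $B_k$.

Let $\xi=(\xi_k)$ be tangent vectors at the nodes. For each $k$, choose $n$ nodes within distance $11$ of the points at distance $100n$ on the positive $x_k$-axes. Let $\xi_k+L_kx_k$ be the affine field which interpolates $\xi$ at these nodes and at $q_k$. Let $L_k^+$ and $L_k^-$ be the symmetric and skew parts of $L_k$, and put $I\xi=\sum\psi_k(\xi_k+L_kx_k)$. For symmetric tensors $T$ and $\Theta$ define
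\begin{align*}
\la T;\xi,\Theta\ra&=\sum_k\Bigl(\int\psi_k\,T\cdot(\nabla I\xi+\Theta)+\int_{B_k}\bigl\la\Div T,\,(L_k^++\Theta(q_k))x_k\bigr\ra\Bigr),\\
e(\xi,\Theta)&=\la\xi_j-\xi_i+\Theta(q_i)e,\ e\ra\qquad(e=ij,\text{ in the chart }x_i).
\end{align*}
If $\Div T$ is supported in $\bigcup B_k$, then
\begin{equation}\label{e:forces}
\la T;\xi,0\ra=-\sum_k\int_{B_k}\la\Div T,\ \xi_k+L_k^-x_k\ra.
\end{equation}
Let $K_k(\xi)$ be the sum of the $x$-translation $\xi_k$ and the $x$-rotation $L_k^-$ of $S^N$, at $u(q_k)$. Put
$$\mathcal I(\xi)=\la S;\xi,0\ra+\sum_k\int_{B_k}\Bigl(\la\Div S,\ \xi_k+L_k^-x_k\ra-\la\Phi,K_k(\xi)\ra\Bigr).$$

We write $\approx$ for equality up to
$$C'\Bigl(d^{7/4}\sum|\xi_k|+d^{1/2-n}\|\Theta\|\Bigr),$$
where $\|\Theta\|$ is the $C^{1/2}$ norm for $g_0$. On $B_k$, the normal parts of $\Phi$ and of a unit field $K_k$ are both $O(d^{7/8})$. So $\mathcal I(\xi)\approx\la S;\xi,0\ra$. By \eqref{e:flat}, local computations may be made, up to $\approx$, in Euclidean space with constant $\Theta$. There, $I$ reproduces affine fields, so the pair $(\xi,\Theta)$ acts as the single field $\xi+\Theta x$.

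In Euclidean space, the $k$-th term of $\la T;\xi,0\ra$ vanishes on infinitesimal rigid motions. It involves boundedly many nodes, which are pairwise joined by edges and contain a uniformly nondegenerate simplex. So it is a combination of the corresponding $e(\xi,0)$, with controlled coefficients. Consequently,
\begin{equation}\label{e:bars}
\la T;\xi,\Theta\ra\approx\sum_et_e\,e(\xi,\Theta),\qquad|t_e|\leq C\sup(|T|+|\Div T|).
\end{equation}

Next we identify $S$. Up to $o(\delta^2)$ in $C^1$,
$$S=\sum_ac_a^2\bigl(\tfrac12|\dif z_a|^2\,{\rm Id}-\dif z_a^t\,\dif z_a\bigr).$$
Let $T_a^0$ be the $a$-th term, computed in Euclidean space for $z=\zeta(x)$ if $a$ is a node, and for $z=\zeta(x)\pm P_e\zeta(x-e)$ if $a=e\pm$. It is $O(|x|^{-2n})$, and $\Div T_a^0=-c_a^2\,\dif z^t\Delta z$ is supported in the unit balls about its nodes.

If $a$ is a node, this divergence has no resultant and no moment, by ${\rm O}(n)$-invariance. If $a=e\pm$, then ${\rm O}(n-1)$-invariance shows that the moment about each node vanishes and that the resultants are parallel to $e$. They are opposite, by the decay of $T_a^0$. By \eqref{e:dipole}, the resultant at $0$ is
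$$\pm c_a^2\,|S^{n-1}|\,\nabla\trace\bigl(P_e\,\dif\zeta(x-e)\bigr)\big|_{x=0}.$$
On the axis the trace equals $(2n-2)|x-e|^{-n}$, so this resultant is nonzero.

Cut off $T_a^0$ at radius $1/\eta_0$. The new part of its divergence is $O(\eta_0^{2n+1})$ and orthogonal to the rigid motions. Two applications of the operator of \cite{Bog}, the second to the skew part of the first result, write it as the divergence of a symmetric tensor of size $O(\eta_0^{2n})$, supported within radius $2/\eta_0$. Subtract this tensor, and transfer the result $T_a$ to $M$ by the chart at the first node of $a$. By \eqref{e:forces}, and since $c_{e+}^2-c_{e-}^2=2\gamma s_e$,
$$\sum_a\la T_a;\xi,\Theta\ra\approx\sum_eb_es_e\,e(\xi,\Theta),$$
where $b_e$ is a fixed nonzero multiple of $|e|^{-n-2}$.

Let $E=\delta^{-2}S-\sum T_a$. The bound on $\|z_a-\delta z_a^0\|_a$, summed over $a$, gives $|E|+|\Div E|\leq C\eta_0$. We also have $|\tau|\leq2\delta^3$ and $\la\tau;\xi,\Theta\ra=\int\tau\cdot\Theta$. Applying \eqref{e:bars} to $\delta^{-2}\tau-E$, we find $|t_e|\leq C\eta_0$ such that
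\begin{equation}\label{e:approx}
\la S;\xi,\Theta\ra+\delta^2\sum_e(t_e-b_es_e)\,e(\xi,\Theta)\approx\int\tau\cdot\Theta.
\end{equation}

We can remove the error when $\Theta=0$. The operator $\mathcal R_u$ is bounded on $L^\infty$. By duality, $\|Z\|_1\leq C'd^{-1}\|(\nabla Z)^+\|_1$ for every vector field $Z$. Take $Z=I\xi$, use the local argument which gave \eqref{e:bars}, and absorb the error. This yields
$$\sum|\xi_k|\leq C'd^{-1}\sum|e(\xi,0)|.$$
So the linear form $\mathcal I(\xi)+\delta^2\sum(t_e-b_es_e)e(\xi,0)$ is bounded by $C'd^{3/4}\sum|e(\xi,0)|$. By the Hahn--Banach theorem, changing each $t_e$ by at most $C'd^{3/4}$ makes it vanish. With $s_e'=t_e/b_e$, we have shown that there are $|s_e'|\leq1/2$ such that, for all $\xi$ and $\Theta$,
\begin{gather}
\mathcal I(\xi)+\delta^2\sum b_e(s_e'-s_e)\,e(\xi,0)=0,\label{e:s1}\\
\Bigl|\la S;0,\Theta\ra-\int\tau\cdot\Theta+\delta^2\sum b_e(s_e'-s_e)\,e(0,\Theta)\Bigr|\leq d^{1/4-n}\|\Theta\|.\label{e:s2}
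\end{gather}
We admit all such $s'$. They form a nonempty compact convex set.

\medskip
\emph{Step 4: the normal equation.} Return to the original scale. On $B_i$, the density $\mathcal M_y(F)$ is obtained by pairing
$$\Phi=(g_u^{-1}+S)\cdot A_u+\dif u(\Div S)$$
with the $y$-translations. Let $\hat\chi$ be a cutoff supported in $B_i$ and equal to $1$ for $|x_i|\leq1$. Let $\mathfrak f_i$ be the field normal to $u$ for which the same pairing of $\mathfrak f_i+\hat\chi\,\dif u(\Div S)$ gives $f_{iy}$.

The tangential parts of the $y$-translations are $O(d|A_u|_i)$, and $|\Div S|_i\leq C\delta^2/d$. With Proposition \ref{prop:disc}(ii), this gives $|\mathfrak f_i|_i\leq o(1)|A_u|_i$. Hence
$$R=\pi\Bigl(j\sum\mathfrak f_i-j\,(S-\tau)\cdot A_u\Bigr)\qquad\text{satisfies}\qquad[R]\leq o(1)\Lambda.$$

Let $\beta_i$ be a bump function of integral $1$, supported at distance between $3d$ and $4d$ from $q_i$. Put $\mathcal Bf=\pi\sum(\int\psi_if)\beta_i$. Then $\mathcal Bf$ vanishes on all the $B_i$, and
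$$[\mathcal Bf]\leq C[f],\qquad\|f-\mathcal Bf\|_{-1,p}\leq C'd\,\|f\|_p.$$
Put $\theta=\min(1,\lambda^{3/2}/\|\mathcal BR\|_{-1,p})$ and
$$(v',t')=\mathcal G\bigl(R-(1-\theta)\mathcal BR-Q(v,t)+\mathcal Bk\bigr),$$
where $k\in\mathfrak k$ is the unique element for which the argument is orthogonal to $\mathfrak k$. By Lemma \ref{lem:macro}, $|k|$ and the $W^{-1,p}$ norm of the argument are at most $C'(\lambda^{3/2}+d)$. So $\|v'\|_{1,p}+|t'|\leq\lambda$.

Freezing the coefficients of $L$, and then using the Schauder estimates at scale $d$, gives
$$[\nabla^2\mathcal Gf]\leq C[f]+C'\|f\|_{-1,p}.$$
The first constant is independent of $u_0$, because the principal part of $L$ is scalar and close to the Laplacian. From $\Psi=\pi(j(g_u^{-1}+\tau)\cdot A_u)$ and Lemma \ref{lem:macro} we obtain $[Q]\leq C'(\lambda^{7/8}+d^{7/8})$. Therefore $[\nabla^2v']\leq\Lambda$.

\medskip
\emph{Step 5: the discs are minimal.} We have defined a correspondence from $\mathcal X$ to itself, with closed graph and nonempty convex values. By the Kakutani--Fan theorem \cite{Fan} it has a fixed point, which we now consider. There,
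\begin{equation}\label{e:fixed}
\pi\Bigl(j\,(g_u^{-1}+S)\cdot A_u-j\sum\mathfrak f_i\Bigr)=-(1-\theta)\mathcal BR+\mathcal Bk.
\end{equation}
As $z'=z$, the projections to the factors $S^n$ are harmonic outside the sets $\{|x_i|\leq1\}$, and $\Div S=0$ there. The right side of \eqref{e:fixed} vanishes on $B_i$. So $F$ and $\hat Y_i$ both solve $\mathcal M=f_i$ on $B_i$, with the same boundary values. Both are small in $C^{2,\alpha}$, so they are equal. Thus $F$ agrees with $\Sigma_i$ over $1\leq|x_i|\leq2$, and they have the same fluxes through $\partial B_i$.

The fluxes of a rotation of the factor $a$ through the $\partial B_i$ have sum zero. They vanish at the nodes where $a$ is passive. If $a=e\pm$ and $e=ij$, the flux at $q_j$ is a multiple of $N_a$, which is zero because $\Omega'=\Omega$. So, in all cases, the flux vanishes at the one remaining node too.

By \eqref{e:forces} and \eqref{e:s1}, the fluxes of the $K_i(\xi)$ have sum zero, for every $\xi$. Take $\xi$ supported at a node where $|\mathcal F_i|$ is largest. Proposition \ref{prop:disc}(iii) gives $\max|\mathcal F_i|\leq C\ep\max|\mathcal F_i|$. So all the $\mathcal F_i$ vanish, and all the $\Sigma_i$ are minimal. In particular,
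\begin{equation}\label{e:moments}
\int_{B_i}\la\Phi,Bu\ra\vol_{g_u}=0\qquad\bigl(B\in\so(N+1)\bigr).
\end{equation}

\medskip
\emph{Step 6: the exterior is minimal.} Let $w$ be a smooth section of $\nu$, and put $\Theta=\dif u\odot\dif w-\la w,u\ra g_u$. On $B_i$, $\mathfrak f_i$ is the normal part of $\Phi$. Also, $\Div(S-\tau)$ is supported in $\bigcup B_i$. So \eqref{e:Phi} and integration by parts give
$$\int\la R,w\ra\vol_{g_0}=\sum_i\int_{B_i}\la\Phi,w\ra\vol_{g_u}+\int(S-\tau)\cdot\Theta\,\vol_{g_u}.$$
By \eqref{e:moments}, on $B_i$ we may replace $w$ by $w'=w-Bu-cu$. Choose bounded $B$ and $c$ such that $w'=0$ and $\la\dif u,\dif w'\ra=\Theta$ at $q_i$. The normal parts of $\Phi$ then contribute $O(d)$ in total. As $u$ is bounded in $C^{1,7/8}$, the tangential parts contribute the terms with $\Div S$ in $d^n\la S;0,\Theta\ra$, up to $O(d^{7/8})$. Now \eqref{e:s2} gives
$$\Bigl|\int\la R,w\ra\vol_{g_0}\Bigr|\leq C'd^{1/4}\|w\|_{C^2}.$$
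Since $R$ is bounded in $L^p$, it follows that $\|R\|_{-1,p}\to0$ as $d\to0$, uniformly over the fixed points. So $\theta=1$ for small $d$.

Outside the $B_i$, the field $\Phi$ is normal to $u$, and now $\pi(j\Phi)=\mathcal Bk$. Write $k=\pi(Bu_0)$ with $|B|\leq C'|k|$. By \eqref{e:Phi} we have $\int_M\la\Phi,Bu\ra\vol_{g_u}=0$, and by \eqref{e:moments} the $B_i$ contribute nothing. Thus $\|k\|_2^2\leq C'(\lambda^{7/8}+d)|k|^2$, and $k=0$. Hence $F$ is minimal outside the $B_i$.

Replace each $F(B_i)$ by $\Sigma_i$. The model disc $\Sigma_0$ is rotationally symmetric, so it is diffeomorphic to $B_i$ by a map which is the given identification near the boundary. We obtain a $C^{2,\alpha}$ minimal immersion of $M$. By elliptic regularity, it is smooth after reparametrization.

\medskip
\emph{Step 7: the immersion is injective.} Consider the factor of the node $i$. By \eqref{e:z} and Proposition \ref{prop:disc}(i), the set $\{|z_i|\leq\delta/C\}$ is avoided by $\Sigma_i$, and by the exterior points within distance $10d$ of $q_i$. Every point is of one of these two kinds, for some $i$. On the other hand, the bound \eqref{e:decay} for $|z_i|$ holds at all the exterior points and, by (i), on all the other discs.

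So two points with the same image correspond to points of $M$ at distance at most $Cd$. If they lie in the same disc, they are equal. If exactly one of them lies in some $\Sigma_j$, then $|z_j|\leq C\delta$ there. Since $\delta=o(\ep)$, that point lies in the graph part of $\Sigma_j$. Finally, within distance $Cd$ of a node, the exterior and the graph parts together project injectively to $S^N$, onto a graph of small slope. So the two points are equal.
\end{proof}

\begin{cor}
Every closed connected manifold of dimension at least three has a minimal embedding into a compact simply connected Lie group with a bi-invariant metric, and also into a Hermitian symmetric space of compact type.
\end{cor}
\begin{proof}
Up to scale, $S^k$ is a totally geodesic submanifold of ${\rm Spin}(k+1)$, by the Cartan embedding. It is also a totally geodesic submanifold of the complex quadric ${\rm Gr}_2^+(k+2,\R)$, as the set of oriented planes containing a fixed vector. Apply this to each factor in Theorem \ref{thm:main}.
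\end{proof}

\begin{rem}
The product structure is used twice. A Lawlor neck exerts a torque which tends to change the angle between its ends. In $X$ this change is not induced by a Killing field, so the diagonal sphere can absorb the torque, whereas an equator of a single round sphere cannot. Also, the radii are among the unknowns of the fixed point problem, and the proof does not allow us to prescribe them.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ArePac}
C.~Arezzo, F.~Pacard, Complete, embedded, minimal $n$-dimensional submanifolds in $\mathbb C^n$, \textit{Comm. Pure Appl. Math.}, {\bf 56} (2003) 283--327.

\bibitem{Bog}
M.~E.~Bogovski\u\i, Solution of the first boundary value problem for an equation of continuity of an incompressible medium, \textit{Dokl. Akad. Nauk SSSR}, {\bf 248} (1979) 1037--1040.

\bibitem{Bry82}
R.~L.~Bryant, Conformal and minimal immersions of compact surfaces into the $4$-sphere, \textit{J. Differential Geom.}, {\bf 17} (1982) 455--473.

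\bibitem{Bry85}
R.~L.~Bryant, Lie groups and twistor spaces, \textit{Duke Math. J.}, {\bf 52} (1985) 223--261.

\bibitem{BurRaw}
F.~E.~Burstall, J.~H.~Rawnsley, \textit{Twistor theory for Riemannian symmetric spaces}, Lecture Notes in Math., 1424, Springer, Berlin, 1990.

\bibitem{CoiFef}
R.~R.~Coifman, C.~Fefferman, Weighted norm inequalities for maximal functions and singular integrals, \textit{Studia Math.}, {\bf 51} (1974) 241--250.

\bibitem{CdV}
Y.~Colin de Verdi\`ere, Sur une hypoth\`ese de transversalit\'e d'Arnold, \textit{Comment. Math. Helv.}, {\bf 63} (1988) 184--193.

\bibitem{DLP}
G.~Deschamps, E.~Loubeau, R.~Pantilie, Harmonic maps and twistorial structures, arXiv preprint, 2018.

\bibitem{Dre}
A.~Dress, Newman's theorems on transformation groups, \textit{Topology}, {\bf 8} (1969) 203--207.

\bibitem{Ebi}
D.~G.~Ebin, The manifold of Riemannian metrics, \textit{Global Analysis}, Proc. Sympos. Pure Math., 15, Amer. Math. Soc., 1970, 11--40.

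\bibitem{Fan}
K.~Fan, Fixed-point and minimax theorems in locally convex topological linear spaces, \textit{Proc. Nat. Acad. Sci. U.S.A.}, {\bf 38} (1952) 121--126.

\bibitem{FirTsi}
B.~Firester, R.~Tsiamis, Topology of minimal surfaces in the sphere from capillarity, arXiv:2604.04928.

\bibitem{GegGud}
J.~M.~Gegenfurtner, S.~Gudmundsson, Compact minimal submanifolds of the Riemannian symmetric spaces $SU(n)/SO(n)$, $Sp(n)/U(n)$, $SO(2n)/U(n)$, $SU(2n)/Sp(n)$ via complex-valued eigenfunctions, arXiv:2405.03412.

\bibitem{HarLaw}
R.~Harvey, H.~B.~Lawson, Calibrated geometries, \textit{Acta Math.}, {\bf 148} (1982) 47--157.

\bibitem{HsiLaw}
W.-Y.~Hsiang, H.~B.~Lawson, Minimal submanifolds of low cohomogeneity, \textit{J. Differential Geom.}, {\bf 5} (1971) 1--38.

\bibitem{Kap}
N.~Kapouleas, Doubling and desingularization constructions for minimal surfaces, arXiv:1012.5788.

\bibitem{Lawlor}
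G.~Lawlor, The angle criterion, \textit{Invent. Math.}, {\bf 95} (1989) 437--446.

\bibitem{Law}
H.~B.~Lawson, Complete minimal surfaces in $S^3$, \textit{Ann. of Math. (2)}, {\bf 92} (1970) 335--374.

\bibitem{McL}
R.~C.~McLean, Deformations of calibrated submanifolds, \textit{Comm. Anal. Geom.}, {\bf 6} (1998) 705--747.

\bibitem{Nas}
J.~Nash, $C^1$ isometric imbeddings, \textit{Ann. of Math. (2)}, {\bf 60} (1954) 383--396.

\bibitem{NeuWig}
J.~von Neumann, E.~Wigner, \"Uber merkw\"urdige diskrete Eigenwerte, \textit{Phys. Z.}, {\bf 30} (1929) 465--467.

\bibitem{Yau}
S.-T.~Yau, Problem section, \textit{Seminar on Differential Geometry}, Ann. of Math. Stud., 102, Princeton Univ. Press, 1982, 669--706.

\bibitem{Zha}
Y.~Zhang, Minimal products via weighted spheres, arXiv:2609.24886.

\end{thebibliography}
\end{document}
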